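# Soliton resolution for the self-dual Chern–Simons–Schrödinger equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the self-dual Chern–Simons–Schrödinger equation in the plane, with no symmetry assumption and no restriction on the size of the data. The result covers every finite-time blow-up solution in $H^1$ and every global solution in $H^{1,1}$. Convergence holds along all times, with a polynomial rate. We also construct solutions with any number of solitons, and solutions that blow up at any prescribed finite set. The main tool is a stability estimate for the Bogomol'nyi equation that is uniform over all bubbling configurations of bounded mass.

## 1. Introduction

We study the Jackiw–Pi system [JP] for $u:I\times\mathbb R^2\to\mathbb C$:

$$
\begin{gathered}
iD_0u+(D_1^2+D_2^2)u+|u|^2u=0,\\
\partial_1A_2-\partial_2A_1=-\tfrac12\rho,\qquad
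\partial_tA_1-\partial_1A_0=-J_2,\qquad \partial_tA_2-\partial_2A_0=J_1 .
\end{gathered}\tag{CSS}
$$

Here $D_\alpha=\partial_\alpha+iA_\alpha$, $D=(D_1,D_2)$, $\rho=|u|^2$ and $J=\operatorname{Im}(\bar uDu)$. Up to exchanging $x_1$ and $x_2$, this is the cubic case of the system whose radial standing waves were studied by Pomponio and Ruiz [PR]. We show that its standing waves and free radiation account for all of its asymptotic dynamics, in the classes above.

We use the Coulomb gauge. With $x^\perp=(-x_2,x_1)$ and $K(x)=x^\perp/(2\pi|x|^2)$,
$$A=A[u]=-\tfrac12K*\rho,\qquad A_0=K_1*J_1+K_2*J_2 .$$
Write $z=x_1+ix_2$, $D_\pm=D_1\pm iD_2$, $\|\cdot\|=\|\cdot\|_{L^2(\mathbb R^2)}$ and $H^{1,1}=\{u\in H^1:xu\in L^2\}$. A *solution* is a distributional solution in $C(I;H^1)$. It conserves
$$M=\|u\|^2,\qquad E=\tfrac12\|Du\|^2-\tfrac14\|\rho\|^2=\tfrac12\|D_+u\|^2 .$$

For $N\ge1$, the *solitons of degree $N$* are
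$$\mathcal S_N=\Big\{\sqrt8\,\frac{PS'-P'S}{|P|^2+|S|^2}\ :\ P,S\in\mathbb C[z]\text{ coprime},\ \max(\deg P,\deg S)=N\Big\}.$$
Put $\mathcal S_0=\{0\}$ and $\mathcal S=\bigcup_N\mathcal S_N$. Elements of $\mathcal S_N$ are static solutions of mass $8\pi N$, and $\mathcal S$ is exactly the set of $H^1$ functions of zero energy [ALN, Theorem 2]. The family $\mathcal S_N$ has real dimension $4N$. The family $\mathcal S_1$ consists of the translates, dilates and phase rotations of $\sqrt8/(1+|x|^2)$.

### Previous results

The best known result is due to Kim, Kwon and Oh [KKO1]. They proved soliton resolution for *equivariant* solutions $u=f(t,r)e^{im\theta}$, in $H^1$ for blow-up and in $H^{1,1}$ for global solutions. In that class at most one soliton appears. They remark that spatially separated multi-solitons may exist without symmetry. Also under equivariance, Liu and Smith [LS] proved scattering below the soliton mass, and Li and Liu [LL] and Dodson [Do] classified threshold solutions.

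Without symmetry, the known results include local well-posedness [BBS, Hu, Li], scattering for small localized data [OP], and a sharp mass condition for global existence [A]. I know of no earlier description of general large solutions.

For related equations, Kim and Kwon [KK] proved soliton resolution without symmetry for the one-dimensional integrable Calogero–Moser derivative NLS. For the mass-critical NLS, a recent preprint of Zhang [Z] shows that blow-up concentrates mass at finitely many points, but does not identify the profiles.

### New results

**Theorem 1 (finite time).** Let $u$ be a solution on $[t_0,T)$ with $T<\infty$. There exist $k\ge0$, distinct points $\xi_1,\dots,\xi_k$, integers $N_j\ge1$, a function $u^*\in L^2$ and solitons $Q_j(t)\in\mathcal S_{N_j}$ such that, for every $\gamma<\frac12$,
$$\Big\|u(t)-\sum_{j=1}^kQ_j(t)-u^*\Big\|=O\big((T-t)^\gamma\big)\qquad(t\to T).$$
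The solution continues past $T$ if and only if $k=0$. Moreover:

1. $|u(t)|^2dx\rightharpoonup|u^*|^2dx+\sum_j8\pi N_j\delta_{\xi_j}$, and $M=\|u^*\|^2+8\pi\sum_jN_j$.
2. For every $R>0$, $\ \limsup_{t\to T}\|Q_j(t)\|_{L^2(|x-\xi_j|>R(T-t))}\le\sqrt{8E}/R$.
3. If $k\ge1$, then $E>0$ and $\|\nabla u(t)\|\ge c\,(ME)^{-1/2}(T-t)^{-1}$, with $c>0$ absolute.
4. $u^*=\zeta\prod_j\big(\frac{z-\xi_j}{|z-\xi_j|}\big)^{2N_j}$ for some $\zeta\in H^1$.

**Theorem 2 (infinite time).** Let $u$ be a solution on $[t_0,\infty)$ with $u(t_0)\in H^{1,1}$. There exist $k\ge0$, distinct velocities $v_1,\dots,v_k$, integers $N_j\ge1$, a function $u_+\in L^2$ and solitons $Q_j(t)\in\mathcal S_{N_j}$ such that, for every $\gamma<\frac12$,
$$\Big\|u(t)-\sum_{j=1}^ke^{\frac i2v_j\cdot x-\frac i4|v_j|^2t}\,Q_j(t,x-v_jt)-e^{it\Delta}u_+\Big\|=O(t^{-\gamma})\qquad(t\to\infty).$$
Moreover $M=\|u_+\|^2+8\pi\sum_j N_j$, and $\limsup_{t\to\infty}\|Q_j(t)\|_{L^2(|x|>R)}\le C/R$ for all $R>0$.

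**Theorem 3 (multi-solitons exist).** Let $v_1,\dots,v_k$ be distinct, and let $Q_j\in\mathcal S_{N_j}\cap H^{1,1}$ be nonzero. There is an $H^{1,1}$ solution on some $[T_0,\infty)$ whose resolution has exactly the velocities $v_j$, the degrees $N_j$, and $u_+=0$. It satisfies $|u(t,\cdot+v_jt)|^2\rightharpoonup|Q_j|^2$ locally as measures. There is also a finite-time blow-up solution with blow-up points $\xi_j=v_j$, degrees $N_j$, and $u^*=0$.

Every degree $N\ge2$ is allowed here: take $\sqrt8Nz^{N-1}/(1+|z|^{2N})$.

**Corollary 4 (rigidity and threshold).** If $k=1$ and $u^*=0$ in Theorem 1, then
$$u(t,x)=\frac1{T-t}\,e^{-\frac{i|x-\xi_1|^2}{4(T-t)}}\,Q\Big(\frac{x-\xi_1}{T-t}\Big)$$
for some $Q\in\mathcal S_N\cap H^{1,1}$ with $N\ge2$. Every solution with $M\le8\pi$ is global. If its data lie in $H^{1,1}$, it scatters in $L^2$.

The explicit solutions in Corollary 4 attain the rate in Theorem 1(3). Blow-up occurs at masses arbitrarily close to $8\pi$ [KKO2].

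The proofs rest on the local form (Proposition 8) of the following uncertainty principle modulo solitons.

**Theorem 5.** If $u\in H^{1,1}$ and $\|u\|^2\le M$, then
$$\inf_{Q\in\mathcal S}\|u-Q\|^2\le C(M)\,\|xu\|\,\|D_+u\|.$$

**Scope.** The weight in Theorem 2 is also assumed in [KKO1]. We do not determine the motion of $Q_j(t)$ inside the finite-dimensional family $\mathcal S_{N_j}$. In particular, it may degenerate.

**Method.** The proof in [KKO1] uses coercivity of the energy outside one soliton. This fails without symmetry. For example, $(P,S)=(z,z^2+\lambda)$ gives a zero-energy function consisting of two concentric bubbles, of scales $1$ and $\lambda\ll1$.

We therefore do not extract bubbles one at a time. We encode $u$ in an $SU(2)$ connection whose curvature is $D_+u$. For exact solitons this is the classical zero-curvature form of the Liouville equation (see [Du]). An $L^2$ curvature bound is subcritical in two dimensions, so in a good gauge the connection is small on small discs, however much $u$ concentrates. All the bubbles are then carried by one meromorphic function.

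## 2. Preliminaries

We use three results from the literature.

**(F1) Local theory** ([Li, Theorem 1.1], with unconditional uniqueness from [Hu]). Data in a ball of $H^1$ have unique solutions on a time interval depending only on the ball. On that ball the flow map is continuous in $H^1$ and Lipschitz in $L^2$. Higher regularity persists, and $M$ and $E$ are conserved.

**(F2) Uhlenbeck's gauge** ([U, Theorem 1.3]). Let $B$ be the unit disc and $\Omega\in W^{1,2}(B)$ an $\mathfrak{su}(2)$-valued 1-form. Suppose $F_\Omega=d\Omega+\Omega\wedge\Omega$ has $L^2(B)$ norm below an absolute constant. Then there is $G\in W^{2,2}(B;SU(2))$ such that $a=G\Omega G^{-1}-dG\,G^{-1}$ satisfies $\|a\|_{W^{1,2}(B)}\le C\|F_\Omega\|_{L^2(B)}$.

**(F3) Dufresnoy's inequality** ([Ha, Theorem 6.1]). Let $f$ be meromorphic on $B_s(z_0)$ and put $f^\#=|f'|/(1+|f|^2)$. If $\int_{B_s(z_0)}(f^\#)^2\le\pi/2$, then $f^\#(z_0)^2\le\frac{2}{\pi s^2}\int_{B_s(z_0)}(f^\#)^2$.

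### Identities

Since $[D_1,D_2]=-\frac i2\rho$, we have $D_-D_+=D_1^2+D_2^2+\frac12\rho$. For $f\in H^1$, in distributions,
$$|Df|^2-\tfrac12\rho|f|^2=|D_+f|^2+\operatorname{curl}\operatorname{Im}(\bar fDf).\tag{2.1}$$

Define the reduced current $Y=J-\frac12\nabla^\perp\rho$. Then $Y_1+iY_2=-i\bar uD_+u$, so $|Y|=|u||D_+u|$. Also $A_0=\frac12\rho+V$, where $V=K_1*Y_1+K_2*Y_2$. Thus (CSS) gives
$$i\partial_tu+D_-D_+u=Vu\quad\text{in }C(I;H^{-1}),\qquad\quad\partial_t\rho+2\operatorname{div}Y=0.\tag{2.2}$$

The momentum law, with summation over $\beta\in\{1,2\}$, is
$$\partial_tJ_\alpha=-2\partial_\beta\operatorname{Re}(\overline{D_\beta u}\,D_\alpha u)+\tfrac12\partial_\alpha(\Delta\rho+\rho^2).\tag{2.3}$$
For smooth solutions this is the usual computation, in which the Lorentz force vanishes by the field equations. It extends to $H^1$ solutions by (F1).

Bounds on $M$ and $\|Du\|$ give a bound on $\|u\|_{H^1}$. Indeed, $|\nabla|u||\le|Du|$ bounds $\rho$ in $L^1\cap L^3$, and hence $A$ in $L^\infty$.

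Throughout, $\kappa=\|D_+u\|=\sqrt{2E}$. The next two lemmas adapt arguments of Banica [B] and of Ogawa and Tsutsumi [OT], respectively.

**Lemma 6.** For a solution $u$ and a bounded Lipschitz function $\phi\ge0$,
$$\big|\,\|\phi u(t)\|-\|\phi u(s)\|\,\big|\le2\kappa\operatorname{Lip}(\phi)\,|t-s|.$$

*Proof.* By (2.2), $\big|\frac d{dt}\|\phi u\|^2\big|=4\big|\int\phi\nabla\phi\cdot Y\big|\le4\kappa\operatorname{Lip}(\phi)\|\phi u\|$. ∎

Take $\phi=\min(|x|,R)$ and let $R\to\infty$. For $H^{1,1}$ data, $\|xu(t)\|$ is then finite and continuous, so $u\in C(I;H^{1,1})$.

**Lemma 7.** There are absolute constants $m_0,C_0>0$ with the following property. If $u\in H^1$, $\chi\ge0$ is bounded and Lipschitz, and $\int_{\{\chi>0\}}\rho\le m_0$, then
$$\|\chi Du\|\le C_0\big(\|\chi D_+u\|+\|u\nabla\chi\|\big).$$

*Proof.* Integrating (2.1) with $f=\chi u$ gives $\|D(\chi u)\|^2=\|D_+(\chi u)\|^2+\frac12\|\chi\rho\|^2$. By the Sobolev inequality,
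$$\|\chi\rho\|\le C\|\nabla(\chi\rho)\|_{L^1}\le C\sqrt{m_0}\,\big(2\|\chi Du\|+\|u\nabla\chi\|\big).$$
For small $m_0$, the term $\|\chi Du\|$ on the right is absorbed. ∎

### Pseudoconformal symmetry

For $t>0$, let $\mathcal T_tf(x)=t^{-1}e^{i|x|^2/4t}f(x/t)$. This map is unitary on $L^2$. If
$$u(t)=\mathcal T_tU(-1/t),\tag{2.4}$$
then $u$ is an $H^{1,1}$ solution if and only if $U$ is one [JP]. In the Coulomb gauge this follows from the same symmetry of the free equation and the identities
$$A[u](x)=t^{-1}A[U](y),\qquad V[u](x)=t^{-2}V[U](y)-t^{-1}y\cdot A[U](y),\qquad y=x/t.$$
We also have
$$D_+u=\mathcal T_t\big(t^{-1}D_+U+\tfrac i2zU\big).\tag{2.5}$$

## 3. Stability of the Bogomol'nyi equation

**Proposition 8.** For every $M$ there are $\varepsilon_0,C>0$ with the following property. Let $u\in H^1$ with $\|u\|^2\le M$, let $B_r=B_r(\xi)$, and set
$$\varepsilon=r\|D_+u\|_{L^2(B_r)}+r^{-1}\|(x-\xi)u\|_{L^2(B_r)}.$$
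Then there is $Q\in\mathcal S$ with
$$\|u\mathbf 1_{B_r}-Q\|\le C\varepsilon.\tag{3.1}$$
If $\varepsilon\le\varepsilon_0$, then $Q$ can be chosen so that also, for every $p\in[2,\infty)$,
$$\big\|(|u|-2|Q|)_+\big\|_{L^p(B_{r/2})}\le C(M,p,r).\tag{3.2}$$

*Proof.* By translation and scaling we may take $B_r=B$, the unit disc. If $\varepsilon>\varepsilon_0$, take $Q=0$. So assume $\varepsilon\le\varepsilon_0$. Below, $O(\cdot)$ denotes a pointwise bound, and constants may depend on $M$.

Write $A=-\nabla^\perp\Phi$ with $\int_B\Phi=0$. Since $\|\nabla\Phi\|_{L^1(B)}\le CM$, Poincaré's inequality gives
$$\|\Phi\|_{L^1(B)}\le C.\tag{3.3}$$
Put $w=u/\sqrt8$, and keep the connection $A=A[u]$. Then $\Phi_{z\bar z}=|w|^2$ and $D_+w=2(w_{\bar z}+\Phi_{\bar z}w)$.

**Step 1: a small connection.** Define $\Omega=\Omega'dz+\Omega''d\bar z$ by
$$\Omega'=\begin{pmatrix}\Phi_z/2&0\\ w&-\Phi_z/2\end{pmatrix},\qquad
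\Omega''=\begin{pmatrix}-\Phi_{\bar z}/2&-\bar w\\0&\Phi_{\bar z}/2\end{pmatrix}.$$
This form is $\mathfrak{su}(2)$-valued and lies in $W^{1,2}(B)$. Because $\Phi_{z\bar z}=|w|^2$, the diagonal part of its curvature vanishes:
$$\partial_z\Omega''-\partial_{\bar z}\Omega'+[\Omega',\Omega'']=-\frac12\begin{pmatrix}0&\overline{D_+w}\\ D_+w&0\end{pmatrix}.$$
By (F2) and the Sobolev embedding, there are $G$ and $a=a'dz+a''d\bar z$ with
$$dG+aG=G\Omega,\qquad\|a\|_{L^p(B)}\le C_p\varepsilon\quad(p<\infty).$$
Let $\psi,\psi^*$ be the columns of $G$, so that $|\psi|=1$ and $\det(\psi,\psi^*)=1$. The first column of $dG+aG=G\Omega$ gives
$$\psi_{\bar z}+a''\psi=-\tfrac12\Phi_{\bar z}\psi,\qquad w=\det(\psi,\psi_z+a'\psi).\tag{3.4}$$

**Step 2: a holomorphic curve.** The map $h\mapsto\frac1{\pi z}*(\mathbf 1_Ba''h)$ has norm at most $C\|a\|_{L^4(B)}\le C\varepsilon$ on matrix-valued $L^\infty(B)$. So a Neumann series solves $h=I-\frac1{\pi z}*(\mathbf 1_Ba''h)$. With the Calderón–Zygmund inequality we get
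$$h_{\bar z}=-a''h,\qquad h=I+O(\varepsilon),\qquad\|\nabla h\|_{L^p(B)}\le C_p\varepsilon .$$
Set $F=(F_1,F_2)=e^{\Phi/2}h^{-1}\psi$. By (3.4), $F$ is holomorphic on $B$. It has no zeros, since
$$|F|^2=e^\Phi(1+O(\varepsilon)).\tag{3.5}$$
Substituting $\psi=e^{-\Phi/2}hF$ in (3.4) gives
$$w=e^{-\Phi}\det h\,\det(F,F_z)+\det\big(\psi,(h_zh^{-1}+a')\psi\big).$$
Thus, with $w_F=\det(F,F_z)/|F|^2$,
$$w=(1+O(\varepsilon))\,w_F+e_1,\qquad\|e_1\|_{L^p(B)}\le C_p\varepsilon.\tag{3.6}$$
In particular $\|zw_F\|_{L^2(B)}\le C\varepsilon$.

**Step 3: a rational map.** Multiplying $F$ by a constant matrix in $SU(2)$ changes neither $|F|$ nor $w_F$. So we may assume $F_2(\frac12)=0$. Then $f=F_2/F_1$ is meromorphic, $f(\frac12)=0$, and $f^\#=|w_F|$.

Apply (F3) on discs of radius $\frac18$. It gives $f^\#\le C\varepsilon$ on the annulus $\mathcal R=\{\frac14\le|z|\le\frac78\}$. Integrating along paths in $\mathcal R$, we obtain
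$$|f|\le C\varepsilon\quad\text{on }\mathcal R.\tag{3.7}$$
Hence $F_1$ has no zeros on $\mathcal R$. Let $P$ be the monic polynomial having the same zeros as $F_1$ in $B_{1/4}$, with multiplicity, and let $N=\deg P$. Then $F_1=e^HP$ on $B_{7/8}$, with $H$ holomorphic.

Write $f=R+g$, where $R=S/P$ is the sum of the principal parts of $f$ in $B_{1/4}$. Then $\deg S<N$. The polynomials $P,S$ are coprime because $F$ has no zeros. If $N=0$, then $P=1$ and $S=0$.

The function $g$ is the Cauchy integral of $f$ over $|z|=\frac78$. So (3.7) gives $|g|+|g'|\le C\varepsilon$ on $B_{3/4}$, and therefore $|R|\le C\varepsilon$ on $|z|=\frac14$. The maximum principle for $zR$ and Cauchy's estimate give
$$|R'(z)|\le C\varepsilon|z|^{-2}\qquad(|z|\ge\tfrac12).$$
Define
$$q=\frac{PS'-P'S}{|P|^2+|S|^2}=\frac{P^2}{|P|^2}\,\frac{R'}{1+|R|^2}.$$
Then $\sqrt8q\in\mathcal S_N$ and
$$\|q\|_{L^2(|z|\ge1/2)}\le C\varepsilon.\tag{3.8}$$
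On $B_{3/4}$ we have
$$w_F=\frac{F_1^2}{|F_1|^2}\,\frac{R'+g'}{1+|R+g|^2},\qquad\frac{1+|R|^2}{1+|R+g|^2}=1+O(\varepsilon).$$
The second estimate is uniform in the value of $R$. Combining this with (3.6),
$$w=(1+O(\varepsilon))\,e^{2i\operatorname{Im}H}q+e_2\quad\text{on }B_{3/4},\qquad\|e_2\|_{L^p(B_{3/4})}\le C_p\varepsilon.\tag{3.9}$$
Thus $|q|\le2|w|+2|e_2|$ on $B_{3/4}$. Together with (3.8), this yields
$$\pi N=\|q\|^2\le C,\qquad\|zq\|_{L^2(B_{1/2})}\le C\varepsilon.\tag{3.10}$$

**Step 4: the phase.** On $\{\frac12\le|z|\le\frac34\}$ we have $4^{-N}\le|P|\le1$ and $|F|^2=e^{2\operatorname{Re}H}|P|^2(1+|f|^2)$. By (3.5), (3.7) and (3.10), $2\operatorname{Re}H=\Phi+O(1)$ there.

By (3.3), $\operatorname{Re}H$ has bounded $L^1$ norm on some circle of radius in $[\frac58,\frac34]$. The Schwarz integral formula then gives $|H'|\le C$ on $B_{1/2}$. Hence $e^{2i\operatorname{Im}H}=e^{i\vartheta}+O(|z|)$ on $B_{1/2}$, for a real constant $\vartheta$.

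Now (3.9) and (3.10) give $\|w-e^{i\vartheta}q\|_{L^2(B_{1/2})}\le C\varepsilon$. Also $\|u\|_{L^2(B\setminus B_{1/2})}\le2\varepsilon$. With (3.8), this proves (3.1) for $Q=\sqrt8e^{i\vartheta}q$, which is the soliton of the pair $(P,e^{i\vartheta}S)$. Estimate (3.2) follows from (3.9). ∎

*Proof of Theorem 5.* We have $\|u\|_{L^2(|x|>r)}\le\|xu\|/r$. So (3.1) gives $\inf_Q\|u-Q\|\le C(r\|D_+u\|+r^{-1}\|xu\|)$ for every $r>0$. Take the infimum over $r$. ∎

## 4. Proof of Theorem 1

Constants may now depend on the solution, but not on $t$ or on the small length $\ell$ used below.

**Step 1: the limit measure.** Lemma 6 with $\phi=\min\{1,(|x|/R-1)_+\}$ shows that the measures $\rho(t)dx$ are tight. It also shows that $\|\phi u(t)\|$ converges as $t\to T$ for every bounded Lipschitz $\phi\ge0$. Hence $\rho(t)dx$ converges narrowly to a measure $\mu$ of mass $M$, and
$$\big|\,\|\phi u(t)\|-\|\phi\|_{L^2(\mu)}\big|\le2\kappa\operatorname{Lip}(\phi)\,(T-t).\tag{4.1}$$

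Let $Z=\{\xi_1,\dots,\xi_k\}$ be the finite set of points with $\mu(\{\xi\})\ge m_0/2$. Put
$$d(x)=\operatorname{dist}(x,Z),\qquad m(r)=\mu(\{0<d<r\})^{1/2}.$$
Then $m(r)\to0$ as $r\to0$. If $Z=\emptyset$, we set $d=\infty$ and $m=0$.

Each point outside $Z$ has a closed neighbourhood of $\mu$-measure less than $m_0$, and so does infinity. For $t$ near $T$, Lemma 7 applies on such a neighbourhood. A finite covering gives
$$\sup_t\|Du(t)\|_{L^2(d\ge r)}<\infty\qquad\text{for each }r>0.\tag{4.2}$$
If $Z=\emptyset$, then $u$ is bounded in $H^1$ and continues past $T$. Conversely, if $u$ continues, then $\mu$ has no atoms and $Z=\emptyset$.

**Step 2: bounds down to the parabolic scale.** Fix $r_0>0$ such that the discs $B_{3r_0}(\xi_j)$ are disjoint and $m(3r_0)\le\sqrt{m_0}/2$. Let $\ell$ be small and $T-\ell^2\le t<T$.

For $R\ge\ell$, apply (4.1) to $\phi=\min\{d/\ell,\,1,\,(R+\ell-d)_+/\ell\}$. This gives
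$$\|\min(d/\ell,1)\,u(t)\|_{L^2(d\le R)}\le m(R+\ell)+2\kappa\ell.\tag{4.3}$$
Set $\Lambda=1+m(6\ell)/\ell$, and note that $\ell\Lambda\to0$ as $\ell\to0$. Taking $R=5\ell$,
$$\|\min(d/\ell,1)\,u(t)\|_{L^2(d\le5\ell)}\le C\ell\Lambda.\tag{4.4}$$
Taking $R=2r_0$ shows that $\{\ell\le d\le2r_0\}$ carries mass at most $m_0$.

Use Lemma 7 with a cutoff that rises on $\ell\le d\le2\ell$ and falls on $r_0\le d\le2r_0$. With (4.2) and (4.4), this gives $\|Du(t)\|_{L^2(d\ge2\ell)}\le C\Lambda$. Now multiply $|u|$ by a cutoff that rises on $2\ell\le d\le3\ell$. The product has $H^1$ norm at most $C\Lambda$, so
$$\|u(t)\|_{L^p(d\ge3\ell)}\le C_p\Lambda\qquad(2\le p<\infty).\tag{4.5}$$

Split the kernel $K$ at $|x|=\ell$. For $2<p<\infty$, Young's inequality and (4.5) give
$$\|A(t)\|_{L^p(d\ge4\ell)}\le C_p\big(\ell^{2/p-1}+\ell\Lambda^2\big)\le C_p\,\ell^{2/p-1}\Lambda.\tag{4.6}$$
Finally, $\|Y\|_{L^1}\le\kappa\sqrt M$, so $V(t)$ is bounded in $L^{3/2}+L^\infty$.

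**Step 3: convergence outside $Z$.** Let $\chi=\min\{1,(d/\ell-4)_+\}$. For $T-\ell^2\le t_1<t_2<T$, put $\varphi=\chi^2(u(t_2)-u(t_1))$. Write $D^t$ for the connection at time $t$. Testing (2.2) against $\varphi$ gives
$$\|\chi(u(t_2)-u(t_1))\|^2\le\int_{t_1}^{t_2}\Big(\kappa\|D_+^t\varphi\|+\int|V(t)||u(t)||\varphi|\,dx\Big)dt.$$
The term containing $V$ is at most $C\Lambda^2$, by (4.5) with $p=2$ and $p=6$. For the other term, when $s\in\{t_1,t_2\}$,
$$|D^t_+(\chi^2u(s))|\le|D_+^su(s)|+2|\nabla\chi||u(s)|+\chi\,\big(|A(t)|+|A(s)|\big)|u(s)|.$$
Use (4.4) for the middle term. For the last term use Hölder's inequality, with (4.6) for $p$ close to $2$ and (4.5). For every $\eta>0$ we obtain
$$\|u(t_2)-u(t_1)\|^2_{L^2(d\ge5\ell)}\le C_\eta\,\ell^{-2\eta}\Lambda^2\,(t_2-t_1).$$
Hence there is $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2(d\ge r)$ for every $r>0$. We have $\mu=|u^*|^2dx$ outside $Z$, and
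$$\|u(t)-u^*\|_{L^2(d\ge5\ell)}\le C_\eta\,\ell^{1-\eta}\Lambda\qquad(T-\ell^2\le t<T).\tag{4.7}$$

**Step 4: $u^*\in L^p$ for $2\le p<\infty$.** Away from $Z$ this follows from (4.5). Near $\xi_j$, fix a small $r$ with $3\kappa r+m(2r)\le\varepsilon_0$. By (4.3) with $\ell=R=r$, estimate (3.2) applies on $B_r(\xi_j)$ for all $t$ near $T$.

So, for a sequence $t_n\to T$, there are solitons $Q_n$ such that $(|u(t_n)|-2|Q_n|)_+$ is bounded in $L^p(B_{r/2}(\xi_j))$. Their degrees are bounded, by (3.1).

Normalize the coefficient vector of the pair $(P_n,S_n)$ defining $Q_n$ to have length one. Along a subsequence, $(P_n,S_n)\to(P,S)\ne(0,0)$ and $u(t_n)\to u^*$ almost everywhere. Outside a finite set,
$$|Q_n|\to\sqrt8\,\frac{|PS'-P'S|}{|P|^2+|S|^2}.$$
This limit is bounded, as one sees by cancelling the common factors of $P$ and $S$. Fatou's lemma gives $u^*\in L^p(B_{r/2}(\xi_j))$.

By Hölder's inequality, $m(r)=\|u^*\|_{L^2(d<r)}\le C_\eta r^{1-\eta}$ for every $\eta>0$ and small $r$. Therefore
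$$\Lambda\le C_\eta\,\ell^{-\eta}.\tag{4.8}$$

**Step 5: the solitons.** Take $\ell=\sqrt{T-t}$ and apply Proposition 8 on $B_{5\ell}(\xi_j)$. By (4.4) and (4.8), there is $Q_j(t)\in\mathcal S$ with
$$\|u(t)\mathbf 1_{B_{5\ell}(\xi_j)}-Q_j(t)\|+\|\min(|x-\xi_j|/\ell,1)\,Q_j(t)\|\le C_\eta\,\ell^{1-\eta}.\tag{4.9}$$
Combining this with (4.7), (4.8) and the bound on $m(5\ell)$,
$$\Big\|u(t)-\sum_jQ_j(t)-u^*\Big\|\le C_\eta\,\ell^{1-2\eta}=C_\eta(T-t)^{1/2-\eta}.$$

Apply (4.1) to $\phi=(1-|x-\xi_j|/\ell)_+$. Together with (4.9), it shows that $\|Q_j(t)\|^2\to\mu(\{\xi_j\})>0$. But $\|Q_j(t)\|^2\in8\pi\mathbb Z$. So the degree of $Q_j(t)$ is eventually a constant $N_j\ge1$, and $\mu(\{\xi_j\})=8\pi N_j$. This proves the decomposition and (1).

**Step 6: proof of (2) and (3).** Put $\tau=T-t$. For (2), apply (4.1) to
$$\phi=\min\{|x-\xi_j|/(R\tau),\ 1,\ (6-|x-\xi_j|/\ell)_+\}.$$
For small $\tau$ its Lipschitz constant is $1/(R\tau)$, and $\|\phi\|_{L^2(\mu)}\le m(6\ell)\to0$. Now (4.9) gives (2).

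If $k\ge1$, then $\kappa>0$, since otherwise $\rho$ would be constant in time. Apply (4.1) to $\phi=(1-|x-\xi_1|/(\kappa\tau))_+$. This gives $\|u(t)\|_{L^2(B_{\kappa\tau}(\xi_1))}\ge\sqrt{8\pi}-2\ge3$. Hence
$$9\le\sqrt\pi\,\kappa\tau\,\|u\|_{L^4}^2\le C\kappa\tau\sqrt M\,\|\nabla u\|,$$
which is (3).

**Step 7: proof of (4).** Let $\theta_j=\arg(z-\xi_j)$. In distributions,
$$A(t)\to A^*=-\tfrac12K*\mu=A[u^*]-\sum_j2N_j\nabla\theta_j.$$
By (4.6), this convergence is weak in $L^4(d\ge r)$ for each $r>0$. Since $u(t)\to u^*$ strongly in $L^2(d\ge r)$, we may pass to the limit in $D_+u(t)$. Thus $(2\partial_{\bar z}+i(A_1^*+iA_2^*))u^*$ agrees outside $Z$ with an $L^2$ function.

Put $\zeta=e^{-2i\sum N_j\theta_j}u^*$. By Step 4, $A[u^*]$ is bounded. So $\zeta_{\bar z}$ agrees outside $Z$ with some $g\in L^2$. The distribution $\zeta_{\bar z}-g$ lies in $H^{-1}(\mathbb R^2)$ and has finite support, so it vanishes. Hence $\zeta\in H^1$. ∎

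## 5. Proofs of Theorem 2 and Corollary 4

*Proof of Theorem 2.* Define $U(s)$ by (2.4), with $s=-1/t$, and apply Theorem 1 to $U$ with $T=0$. Call the resulting points $v_j$, the solitons $\widetilde Q_j(s)$, and the remainder $U^*$.

By Theorem 1(4), $U^*\in H^1+W^{1,p}$ for every $1<p<2$. Hence $U^*\in H^{2\gamma}$ for $0<\gamma<\frac12$, and $\|e^{is\Delta}U^*-U^*\|\le C|s|^\gamma$. The function $t\mapsto\mathcal T_te^{-i\Delta/t}U^*$ solves the free equation. So it equals $e^{it\Delta}u_+$ for some $u_+$ with $\|u_+\|=\|U^*\|$.

Set $Q_j(t,x)=t^{-1}\widetilde Q_j(-1/t,\,v_j+x/t)$, which lies in $\mathcal S_{N_j}$. Then
$$\mathcal T_t\widetilde Q_j(-1/t)=e^{\frac i2v_j\cdot x-\frac i4|v_j|^2t}\;e^{i|x-v_jt|^2/4t}\;Q_j(t,x-v_jt).$$
By (4.9) with $\ell=t^{-1/2}$,
$$\|(e^{i|x|^2/4t}-1)Q_j(t)\|\le2\|\min(|x|/\sqrt t,1)\,Q_j(t)\|=O(t^{-\gamma}).$$
Applying the unitary map $\mathcal T_t$ to the decomposition of $U$ now gives the decomposition of $u$. The last two assertions are Theorem 1(1) and (2). ∎

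*Proof of Corollary 4.* Translate so that $T=0$ and $\xi_1=0$. Then $\mu=M\delta_0$. Applying (4.1) to $\min(|x|,R)$ and letting $R\to\infty$ gives $\|xu(s)\|\le2\kappa|s|$.

So $W(t)=\mathcal T_tu(-1/t)$ is an $H^{1,1}$ solution for large $t$. By (2.5), $\|D_+W(t)\|\le2\kappa/t$. Conservation of energy forces $D_+W=0$. By (2.2), $W$ is then a time-independent element $Q\in\mathcal S_N\cap H^{1,1}$. This is the stated formula. Elements of $\mathcal S_1$ decay exactly like $|x|^{-2}$ and are not in $H^{1,1}$, so $N\ge2$.

A blow-up solution with $M\le8\pi$ would have $k=1$, $N_1=1$ and $u^*=0$, which we have just excluded. For $H^{1,1}$ data, the same argument applied to $U$ gives $k=0$ in Theorem 2. Negative times follow from the symmetry $u\mapsto\bar u(-t,x_1,-x_2)$. ∎

## 6. Proof of Theorem 3

We solve backwards from large times and pass to a limit, following Merle [M] and Martel and Merle [MM]. The uniform estimates use only self-duality and the transport of mass. No spectral information about the solitons is needed.

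Since $Q_j\in\mathcal S\cap H^{1,1}$, the explicit formula gives $|Q_j(x)|\le C(1+|x|)^{-3}$.

**Step 1: a modulated energy.** Fix $\delta>0$ with $3\delta<|v_i-v_j|$ for $i\ne j$. Fix $\varepsilon>0$ with $(4+8C_0^2)\varepsilon\le\frac18$. Choose $\sigma>0$ small and a smooth nondecreasing function $\theta:[0,\infty)\to[0,1]$ with
$$\theta=0\text{ on }[0,4\sigma],\qquad\theta=1\text{ on }[\delta,\infty),\qquad r\theta'(r)\le\varepsilon.$$
In this section $d(t,x)=\min_j|x-v_jt|$, $y=x/t$ and $r=d/t$. With $v_j$ a velocity nearest to $y$, define
$$b(t,x)=v_j+\theta(r)(y-v_j).$$
This field equals $y$ for $r\ge\delta$. It is smooth and curl-free, so $b=2\nabla\Psi$ for some real $\Psi$. With $\omega=(y-v_j)/r$,
$$\partial_\alpha b_\beta=t^{-1}(\theta\delta_{\alpha\beta}+r\theta'\omega_\alpha\omega_\beta),\qquad
g:=\partial_tb+(b\cdot\nabla)b=-t^{-1}(1-\theta)(\theta+r\theta')\,r\omega.$$
The field $g$ is curl-free and supported in $\{4\sigma t\le d\le\delta t\}$. It satisfies $|g|\le(\frac14+\varepsilon)\,d/t^2$.

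For an $H^{1,1}$ solution $u$, put $\tilde u=e^{-i\Psi}u$. Its currents are $\tilde J=J-\frac12b\rho$ and $\tilde Y=Y-\frac12b\rho$, and $|\tilde Y|=|u||D_+\tilde u|$. Define
$$\mathcal F(t)=\|D_+\tilde u\|^2=2E-\int b\cdot J+\frac14\int|b|^2\rho .$$
Differentiate using (2.2) and (2.3). Truncation justifies this, because $b$ grows linearly and $u\in C(I;H^{1,1})$. Substituting $Du=e^{i\Psi}(D\tilde u+\frac i2b\tilde u)$, we get
$$-\mathcal F'=\int g\cdot\tilde J+2\int\partial_\alpha b_\beta\operatorname{Re}(\overline{D_\alpha\tilde u}\,D_\beta\tilde u)-\frac12\int\rho^2\operatorname{div}b-\frac12\int\rho\,\Delta\operatorname{div}b.$$

Put $\nu=\|u\|_{L^2(d\ge2\sigma t)}$ and $X=\|D\tilde u\|_{L^2(d\ge4\sigma t)}$. Since $g$ is curl-free, we may replace $\tilde J$ by $\tilde Y$ in the first term. The part $\theta\delta_{\alpha\beta}$ contributes $\frac2t\int\theta\,(|D\tilde u|^2-\frac12\rho^2)$ to the next two terms. By (2.1), this is at most $2\mathcal F/t+C\nu X/t^2$. Therefore
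$$-\mathcal F'\le\frac{\frac14+\varepsilon}{t^2}\,\|d\cdot u\|_{L^2(d\ge4\sigma t)}\sqrt{\mathcal F}+\frac{2\mathcal F}t+\frac{2\varepsilon X^2}t+\frac{C\nu X}{t^2}+\frac{C\nu^2}{t^3}.\tag{6.1}$$

The continuity equation becomes $\partial_t\rho+\operatorname{div}(b\rho)+2\operatorname{div}\tilde Y=0$. Let $\phi(s,x)\ge0$ be Lipschitz, with $|\nabla\phi|\le1$ and $(\partial_s+b\cdot\nabla)\phi\ge0$. As in Lemma 6, for $t\le n$,
$$\|\phi(t)u(t)\|-\|\phi(n)u(n)\|\le2\int_t^n\sqrt{\mathcal F(s)}\,ds.\tag{6.2}$$
If $(\partial_s+b\cdot\nabla)\phi=0$, the same bound holds for the absolute value of the left side.

**Step 2: final data.** Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. For a large integer $n$, put
$$q_j(x)=\chi\Big(\frac{x-v_jn}{\sigma n}\Big)Q_j(x-v_jn).$$
On $B_{3\sigma n}(v_jn)$ the field $\sum_{i\ne j}A[q_i]$ is curl-free, so it equals $-\nabla\Gamma_j$ for some real $\Gamma_j$. Let $u_n$ be the solution with
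$$u_n(n)=e^{i\Psi(n)}\sum_je^{i\Gamma_j}q_j.$$
The phase $\Gamma_j$ cancels the field of the other solitons exactly. Thus $D_+\tilde u_n(n)$ contains only truncation errors:

- The derivative of the cutoff contributes $O(n^{-3})$ in $L^2$.
- The change in each soliton's own potential is $O(n^{-5})$ in $L^\infty$, because $\|K*f\|_{L^\infty}^2\le C\|f\|_{L^1}\|f\|_{L^\infty}$.

Hence $\mathcal F(n)\le Cn^{-6}$. The masses and energies of the $u_n$ are bounded.

**Step 3: the bootstrap.** We claim that for a large $T_0$, independent of $n$, the solution $u_n$ exists on $[T_0,n]$ and satisfies
$$\mathcal F(t)\le t^{-7/2}.\tag{6.3}$$
Assume this holds on $[t_1,n]$ with $t_1\ge T_0$, and let $t\in[t_1,n]$. The right side of (6.2) is then at most $\frac83t^{-3/4}$.

Almost everywhere, $(\partial_s+b\cdot\nabla)d=\theta r\ge0$. So (6.2) applies to $\phi(s,x)=(d(s,x)-\sigma t)_+$. The decay of the $Q_j$ gives $\|\phi(n)u_n(n)\|\le C/t$. For large $T_0$ we conclude that
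$$\|(d-\sigma t)_+\,u_n(t)\|\le3t^{-3/4}.\tag{6.4}$$
It follows that $\|d\cdot u_n\|_{L^2(d\ge4\sigma t)}\le4t^{-3/4}$ and $\nu\le Ct^{-7/4}$. Lemma 7, applied to $\tilde u_n$, gives
$$X\le C_0t^{-7/4}+C\nu/t\le2C_0t^{-7/4}.$$
Inserting these bounds in (6.1),
$$-\mathcal F'\le\big(3+4\varepsilon+8C_0^2\varepsilon+C/t\big)\,t^{-9/2}\le\tfrac{13}4\,t^{-9/2}.$$
Hence $\mathcal F(t)\le\frac{13}{14}t^{-7/2}+Cn^{-6}\le\frac{27}{28}t^{-7/2}$. This strictly improves (6.3).

It remains to exclude blow-up during the backward evolution. Let $\phi_0\ge0$ be 1-Lipschitz and supported in $B_{4\sigma t}$. For $s\ge t$, the function $\phi_0(x-v_js)$ is supported where $b=v_j$. The two-sided form of (6.2) gives
$$\Big|\,\|\phi_0\,u_n(t,\cdot+v_jt)\|-\|\phi_0\,\chi(\cdot/\sigma n)\,Q_j\|\,\Big|\le3t^{-3/4}.\tag{6.5}$$
Fix $r_1>0$ such that each $Q_j$ has mass at most $m_0/4$ on every disc of radius $2r_1$. For large $T_0$, the function $u_n(t)$ then has mass at most $m_0$ on every disc of radius $r_1$. For centres with $d\le3\sigma t$, this follows from (6.5) with $\phi_0=\min\{r_1,(2r_1-|x-x_0|)_+\}$. For the other centres it follows from the bound on $\nu$.

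Square the estimate of Lemma 7 and sum over a covering by such discs with bounded overlap. This bounds $\|Du_n(t)\|$, and hence $\|u_n(t)\|_{H^1}$, independently of $n$ and $t$. By (F1) and continuity, the claim follows.

**Step 4: the limit.** By Step 3 and (6.4), the sequence $u_n(T_0)$ is bounded in $H^{1,1}$. A subsequence converges in $L^2$ to an element of $H^{1,1}$. Let $u$ be the solution with this datum at time $T_0$.

Iterate the $L^2$ Lipschitz bound of (F1), using the uniform $H^1$ bound. It follows that $u$ exists on $[T_0,\infty)$ and that $u_n(t)\to u(t)$ in $L^2$ for each $t$. So $u$ has mass $8\pi\sum_j N_j$, and (6.5) gives $|u(t,\cdot+v_jt)|^2\rightharpoonup|Q_j|^2$.

Define $U$ by (2.4). Its limit measure at $s=0$ has an atom of mass at least $8\pi N_j$ at each $v_j$. These atoms exhaust the mass, so the measure equals $\sum_j8\pi N_j\delta_{v_j}$. Thus $U$ is the required blow-up solution. By the proof of Theorem 2, $u$ is the required multi-soliton. ∎
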